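\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\epsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Bin}{\operatorname{Bin}}

\begin{document}
\title[Degree thresholds for unions of loose cycles]{Exact minimum degree thresholds for disjoint unions of loose cycles in uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all $k\ge3$, $1\le d<k$ and large $n$, we determine exactly the minimum $d$-degree that forces a $k$-uniform hypergraph on $n$ vertices to contain a prescribed spanning union of vertex-disjoint loose cycles. The number of cycles and their lengths are arbitrary. For $k=3$ and $d=1$ the threshold is $\binom{n-1}2-\binom{(3n-2t)/4}2+c$, where $t$ is the number of odd cycles, $c=2$ if $t=0$, and $c=1$ otherwise. With a single cycle, this is a theorem of Han and Zhao.
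\end{abstract}

\maketitle

\section{Introduction}

El-Zahar \cite{EZ} conjectured the following extension of Dirac's theorem: if $n_1+\dots+n_r=n$ and all $n_i\ge3$, then every $n$-vertex graph with minimum degree at least $\sum\lceil n_i/2\rceil$ contains disjoint cycles of lengths $n_1,\dots,n_r$. Abbasi \cite{Ab} proved it for large $n$. We prove the corresponding exact theorem for loose cycles in hypergraphs, for every uniformity and every type of degree.

A \emph{$k$-graph} is a hypergraph whose edges all have size $k$. The degree $\deg(S)$ of a vertex set $S$ counts the edges that contain $S$, and $\delta_d(H)$ is the least degree of a $d$-set in $H$. The cases $d=1$ and $d=k-1$ are called \emph{vertex degree} and \emph{codegree}. A \emph{loose cycle of length} $s\ge3$ arises from a graph cycle with $s$ edges by adding $k-2$ new vertices to each edge. We call the original vertices \emph{joints} and the new ones \emph{private}. A loose cycle is odd or even according to its length, and it is a \emph{triangle} if $s=3$.

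\subsection{Loose cycles in hypergraphs}
The codegree threshold for a loose Hamilton cycle was found asymptotically in \cite{KO,HS,KKMO} and exactly in \cite{CM,HZ2}. For the vertex degree in $3$-graphs, Bu\ss, H\`an and Schacht \cite{BHS} obtained the asymptotic answer, and Han and Zhao the exact one.

\begin{theorem}[\cite{HZ}]\label{thm:HZ}
Let $n$ be large and even. Put $c=2$ if $4\mid n$ and $c=1$ otherwise. Every $n$-vertex $3$-graph $H$ with $\delta_1(H)\ge\binom{n-1}2-\binom{\lfloor3n/4\rfloor}2+c$ has a loose Hamilton cycle.
\end{theorem}

Bastos, Mota, Schacht, Schnitzer and Schulenburg \cite{BMSSS} extended this to the $(k-2)$-degree in $k$-graphs; see \cite{HSW,LS} for work on smaller $d$. Spanning unions of several loose cycles have mainly been studied under codegree conditions. When all cycles have the same fixed length, the threshold was found asymptotically by Mycroft \cite{My} and exactly in \cite{Cz,GH,GHZ}. For arbitrary lengths, Cheng, Rao, Wang and Zhao \cite{CRWZ} found the asymptotic codegree threshold in $3$-graphs.

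Let $F$ be a vertex-disjoint union of $k$-uniform loose cycles of lengths $s_1,s_2,\dots$, with $v(F)$ vertices and $e(F)$ edges. Throughout the paper we write
\[
\tau=\sum_i\lceil s_i/2\rceil,\qquad m=k-d,\qquad
D_j(a)=\sum_{i=j}^{m}\binom ai\binom{n-a-d}{m-i}.
\]
Put $a_1=\tau$ and $a_j=(j-1)e(F)$ for $j\ge4$. With the convention $\binom x{-1}=0$, let
\[
c(F)=\begin{cases}
0&\text{if some $s_i$ is odd},\\
3&\text{if $(k,d)=(3,1)$, all $s_i=4$, and $4\mid n-\tau+1$},\\
\binom{n-\tau-d-1}{k-d-2}&\text{otherwise}.
\end{cases}
\]
The middle case does not occur when $v(F)=n$, because $n-\tau+1$ is then odd.

\begin{theorem}[Main Result]\label{thm:main}
Let $k\ge3$, $1\le d<k$ and $\mu>0$, where $\mu\ge5/2^k$ if $d=1$. For all sufficiently large $n$ the following holds. Let $F$ be a vertex-disjoint union of $k$-uniform loose cycles with $\mu n\le v(F)\le n$. Then $F$ is contained in every $n$-vertex $k$-graph $H$ with
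\begin{equation}\label{eq:deg}
\delta_d(H)>\max\Big(\{D_1(\tau-1)+c(F)\}\cup\{D_j(a_j-1):4\le j\le k-d\}\Big).
\end{equation}
\end{theorem}

The theorem applies to every spanning $F$, for all $k$ and $d$. Its first case is the following corollary, which becomes Theorem~\ref{thm:HZ} when $F$ is one cycle.

\begin{corollary}
Let $n$ be large, and let $F$ be an $n$-vertex union of disjoint $3$-uniform loose cycles, $t$ of which are odd. Put $c=2$ if $t=0$ and $c=1$ otherwise. Every $n$-vertex $3$-graph $H$ with $\delta_1(H)\ge\binom{n-1}2-\binom{(3n-2t)/4}2+c$ contains $F$.
\end{corollary}

The bound \eqref{eq:deg} is sharp for each individual $F$. The constructions are space barriers in the sense of Keevash and Mycroft \cite{KM}. The device of adding all edges through a fixed pair is taken from \cite{HZ}.

\begin{proposition}
For $k,d,n,F$ as in Theorem~\ref{thm:main}, there is an $F$-free $k$-graph on $n$ vertices whose minimum $d$-degree equals the right side of \eqref{eq:deg}.
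\end{proposition}

\begin{proof}
Let $j=1$ or $4\le j\le m$. Split $n$ vertices into sets $A,B$ with $|A|=a_j-1$, and take all $k$-sets with at least $j$ vertices in $A$. The minimum $d$-degree is $D_j(a_j-1)$, attained by the $d$-sets in $B$. For $j=1$ there is no copy of $F$, since $\tau$ vertices are needed to meet all edges of $F$. For $j\ge4$, a copy of $F$ would give $je(F)\le\sum_{f\in E(F)}|f\cap A|\le|A|+e(F)$, because $F$ has $e(F)$ joints. This inequality is false.

Now let $j=1$ and let all cycles be even, so that $e(F)=2\tau$. Add all $k$-subsets of $B$ that contain a fixed pair. This raises the minimum $d$-degree by $\binom{n-\tau-d-1}{k-d-2}$. A copy of $F$ would have two edges inside $B$, but no two edges of $F$ share two vertices.

In the middle case of the definition of $c(F)$, partition $B$ into complete $3$-graphs on four vertices instead. Some cycle of a copy of $F$ would have at most one vertex in $A$, and hence two consecutive edges inside $B$. But no two edges inside $B$ share exactly one vertex.
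\end{proof}

It suffices to prove Theorem~\ref{thm:main} along sequences of pairs $(H,F)$ with
\[
n\to\infty,\qquad e(F)/n\to h,\qquad \tau/n\to\sigma,
\]
because any infinite sequence of counterexamples has such a subsequence. We fix such a sequence, satisfying the hypotheses of the theorem, and take $n$ large. Note that $\mu\le(k-1)h\le1$ and $h/2\le\sigma\le2h/3$. We add isolated vertices to $F$ until it has $n$ vertices. Define
\[
p_0=0,\quad p_1=\sigma,\quad p_2=2\sigma,\quad p_j=(j-1)h\ \ (3\le j<k),\quad p_k=1,
\]
and $\lambda_i=p_i-p_{i-1}$. Then $0<\lambda_1=\lambda_2\le\lambda_3\le\dots\le\lambda_k$. Let
\[
\theta_j=\PP(\Bin(m,p_j)\ge j),\qquad \theta=\max_{j\in[m]}\theta_j,\qquad J=\{j\in[m]:\theta_j=\theta\}.
\]
The following fact is proved at the end of Section~\ref{sec:NE}.

\begin{fact}\label{fact:J}
Every $j\in J$ satisfies $j=1$ or $4\le j\le k-2$.
\end{fact}

Consequently \eqref{eq:deg} gives $\delta_d(H)\ge(\theta-o(1))\binom nm$. We separate the $k$-graphs that resemble one of the constructions from those that do not.

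\begin{definition}
A $k$-graph on $n$ vertices is \emph{$\beta$-extremal} if there are $j\in J$ and a vertex set $A$ with $\big||A|-p_jn\big|\le\beta n$ such that at most $\beta n^k$ edges have fewer than $j$ vertices in $A$.
\end{definition}

\begin{theorem}[Extremal Case]\label{thm:E}
There is $\beta>0$ such that, for large $n$, if $H$ is $\beta$-extremal then $H$ contains $F$.
\end{theorem}

\begin{theorem}[Nonextremal Case]\label{thm:NE}
For every $\beta>0$ and large $n$, if $H$ is not $\beta$-extremal then $H$ contains $F$.
\end{theorem}

Together these give Theorem~\ref{thm:main}. For Theorem~\ref{thm:NE} we use the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}, with a rooted form of the reachability idea of Lo and Markstr\"om \cite{LM}. Our absorbers exchange one vertex for another, so they change no cycle length. Linear programming duality turns the remaining tiling problem into a tail inequality, as in the work on matchings in \cite{AFHRRS,FJ}. We prove that inequality, with its equality cases, from a theorem of Vlassis and Thomas \cite{VT} and a convexity theorem of Ball \cite{Ball}. The idea of deriving sharp tail bounds from \cite{VT} comes from the recent proofs of Feige's conjecture \cite{Fu,NW}. For Theorem~\ref{thm:E} we embed a small part of $F$ by hand and finish with the local lemma, following the packing method of Lu and Sz\'ekely \cite{LuS}.

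Section~\ref{sec:NE} treats the nonextremal case and Section~\ref{sec:E} the extremal case. Section~\ref{sec:CR} discusses a consequence and the cases left open.

\subsection{Notations}
We write $V=V(H)$, and $\alpha\ll\beta$ means that $\alpha$ is small enough in terms of $\beta$. All constants may depend on $k,d,h,\sigma$. Those implicit in $O(\cdot)$ and $\Omega(\cdot)$ depend on nothing else, unless we say so. A \emph{cherry} is a pair of edges sharing exactly one vertex, its \emph{centre}. A choice of \emph{ends} for a cherry consists of one further vertex from each edge. For a differentiable function $g$ we put $g[u,v]=(g(u)-g(v))/(u-v)$ and $g[u,u]=g'(u)$.

We use the following counting form of a theorem of Erd\H os \cite{Er}. For $\delta>0$ and $s\in\mathbb N$ there is $\delta'>0$ such that, if $U_1,\dots,U_k$ are large sets and $E\subseteq\prod U_i$ has density at least $\delta$, then at least a $\delta'$-fraction of the choices of $s$-sets $V_i\subseteq U_i$ satisfy $\prod V_i\subseteq E$.

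\section{Proof of Theorem \ref{thm:NE}}\label{sec:NE}

\subsection{Auxiliary lemmas and proof of Theorem \ref{thm:NE}}
Fix a small $\rho>0$, and let $G$ be the graph of pairs of degree at least $\rho n^{k-2}$ in $H$. Then
\[
\delta(G)\ge(1/2+\rho)n.
\]
Indeed, $G$ is complete if $d\ge2$. If $d=1$, then $\theta\ge\theta_1\ge1-e^{-\mu/2}>2^{1-k}$, while $\deg_H(v)\le\binom{\deg_G(v)}{k-1}+\rho n^{k-1}$ for each vertex $v$.

A \emph{partial embedding} is an injection from a subset of $V(F)$ to $V$ such that each edge of $F$ is either mapped onto an edge of $H$ or has no private vertex embedded. In the second case, if both joints of the edge are embedded, their images must be adjacent in $G$. We extend partial embeddings by two kinds of steps.
\begin{enumerate}[(S1)]
\item Embed a joint at a $G$-neighbour of the images of the (at most two) embedded joints that share an edge with it.
\item Embed the private vertices of an edge whose two joints are embedded.
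\end{enumerate}
Put $r=k-2$. Given distinct $x,y\in V$, consider the family of $r$-tuples of distinct vertices whose first entry is a common $G$-neighbour of $x$ and $y$. If $xy\in G$, consider also the family of $r$-tuples that form an edge with $x,y$. We call all these families \emph{demands}. Each step can be performed with any unused member of a suitable demand, where (S1) uses only the first entry. Every demand has at least $\rho n^r$ members, so each step can avoid any $\rho n/k$ given vertices.

We next choose a small $k$-graph, the \emph{unit}, and certain copies of it in $F$, the \emph{slots}.
\begin{enumerate}[(U1)]
\item If $h<1/(k-1)$, the unit is one vertex. The slots are the isolated vertices.
\item If $h=1/(k-1)$ and $\sigma<2h/3$, the unit is a cherry with ends. A slot consists of two consecutive edges of a cycle of length at least four, with the outer joints as ends.
\item If $h=1/(k-1)$ and $\sigma=2h/3$, the unit is a triangle. The slots are the triangles of $F$.
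\end{enumerate}
In (U1) and (U3) there are no ends. In every case, only the ends of a slot lie in edges of $F$ outside it.

\begin{lemma}[Absorbing Lemma]\label{lem:A}
For every small $\alpha>0$ there is $\xi>0$ such that, for large $n$, there are a set $W\subseteq V$ and a family $\mathcal A$ of disjoint units in $H$, with $|W|,|\mathcal A|\le\alpha n$, that have the following property. Suppose that a partial embedding covers $W$, covers all but at most $\xi n$ vertices of $H$, and maps a slot onto each member of $\mathcal A$, ends to ends. Then $H$ contains $F$.
\end{lemma}

\begin{lemma}[Tiling Lemma]\label{lem:T}
For every $\beta>0$ there is $\gamma>0$ with the following property. Fix $\xi>0$ and a $k$-partite $k$-graph $K$ whose $i$th class has at most $(1+\gamma)\lambda_iv(K)$ vertices for each $i$. Let $H'$ be a $k$-graph on $n$ vertices, $n$ large, with $\delta_d(H')\ge(\theta-\gamma)\binom nm$. If $H'$ is not $\beta$-extremal, then disjoint copies of $K$ cover all but at most $\xi n$ of its vertices.
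\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:NE}]
Take $\gamma$ from Lemma~\ref{lem:T} for $\beta/2$, and let $\alpha\ll\gamma,\beta,\rho$. Take $\xi,W,\mathcal A$ from Lemma~\ref{lem:A}, and let $M$ be an integer with $1/M\ll\xi,\alpha$.

Divide each cycle of $F$ of length greater than $2M$ into consecutive paths with between $M$ and $2M$ edges. From each path remove the last two edges, together with the $2k-3$ vertices that lie in no other edge. We call the components of what remains of $F$ \emph{pieces}. They have at most $2kM$ vertices each and miss at most $2n/M$ vertices in total. A removed edge has only one vertex in the pieces, so any embedding of a union of pieces is a partial embedding.

In case (U1), $F$ has $\Omega(n)$ isolated vertices. Triangles have $\lceil s/2\rceil=2s/3$ and longer cycles have $\lceil s/2\rceil\le3s/5$. So in case (U3) almost all edges lie in triangles, and in case (U2) $\Omega(n)$ edges do not. In the latter case, a piece with $s\ge4$ edges contains $\lfloor s/4\rfloor$ slots separated by at least two edges. In all cases, therefore, some union $F_0$ of pieces with $O(\alpha n)$ vertices contains at least $2\alpha n$ disjoint slots such that no edge outside these slots has two vertices in their union.

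Map $|\mathcal A|$ of these slots onto the members of $\mathcal A$. For each $w\in W$ that is still uncovered, map one joint or isolated vertex of a further slot to $w$. Extend this to an embedding of $F_0$ by steps (S1) and (S2), placing isolated vertices arbitrarily. Let $H'$ be induced on the uncovered vertices. Only $O(\alpha n)$ vertices were removed, so $H'$ satisfies the degree condition of Lemma~\ref{lem:T} and is not $\beta/2$-extremal.

Colour the joints of each cycle alternately $1$ and $2$, giving one joint colour $3$ if the cycle is odd. Give the private vertices of each edge the $k-2$ colours missing from that edge, and give isolated vertices colour $k$. Without the isolated vertices, the colour classes have sizes $\tau,\tau,2e(F)-2\tau,e(F),\dots,e(F)$. Hence the $i$th class has $(\lambda_i+o(1))n$ vertices.

Let $T=T(k,M)$ bound the number of isomorphism types of coloured pieces, and put $\ell=\lfloor n/(M^2T)\rfloor$. If $F-V(F_0)$ has $n_P$ pieces of type $P$, let $K$ consist of $\lfloor n_P/\ell\rfloor$ disjoint copies of each $P$. Then $v(K)\le2M^2T$, so there are boundedly many possibilities for $K$. Moreover, $\ell$ copies of $K$ form a union of pieces that misses at most $(2k+2)n/M$ vertices of $F-V(F_0)$. Thus the classes of $K$ have sizes $(\lambda_i+O(\alpha))v(K)$.

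By Lemma~\ref{lem:T}, disjoint copies of $K$ cover all but $n/M$ vertices of $H'$. Use $\ell$ of them, or all of them if there are fewer. The resulting partial embedding misses at most $(2k+2)n/M\le\xi n$ vertices, and Lemma~\ref{lem:A} applies.
\end{proof}

\subsection{Proof of Lemma \ref{lem:A}}
Let the unit have $t$ vertices. A \emph{switcher} for $u,v\in V$ is a set $Z$ of $t-1$ other vertices such that $Z\cup\{u\}$ and $Z\cup\{v\}$ both span units, with the same specified ends. Let $\eta\ll\alpha\ll\rho$, and let $\Gamma$ be the graph of pairs with at least $\eta n^{t-1}$ switchers.

\begin{claim}
All but at most $\alpha^2n^2$ edges of $G$ belong to $\Gamma$.
\end{claim}

\begin{proof}
In case (U1) the empty set is a switcher for every pair. In case (U3) with $(k,d)=(3,1)$ we have $\theta\ge5/9$. So for any $u,v$ there are at least $n^2/20$ pairs $xz$ with $uxz,vxz\in E(H)$. Adding a common $G$-neighbour $y$ of $x,z$, and edges through $xy$ and $zy$, gives $\Omega(\rho^3n^5)$ switchers.

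In the other cases, suppose that the claim fails. Then at least $\alpha^2\rho n^k$ ordered edges of $H$ begin with a pair in $G\setminus\Gamma$. Apply Erd\H os's theorem to these ordered edges and average. We find $uv\in G\setminus\Gamma$ and $\delta' n^{3k-2}$ complete $k$-partite subgraphs of $H$ with classes $V_1\ni u$, $V_2\ni v$, $V_3,\dots,V_k$ of size three. Here $\delta'>0$ does not depend on $\eta$.

In case (U2), let $T\ni u,v$ have two vertices in each class of such a subgraph. Then $T-u$ and $T-v$ both span cherries with ends $T\cap V_3$. In case (U3) with $k\ge4$, let $T$ omit just one vertex from each of $V_3,V_4$. Then $T-u$ and $T-v$ each have three classes of size two and all other classes of size three, so both span triangles. In both cases $T\setminus\{u,v\}$ is a switcher. In case (U3) with $(k,d)=(3,2)$ the graph $G$ is complete, so we take the cherries above and add one of at least $\rho n/2$ edges through their ends.

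A given set of $i$ vertices other than $u,v$ lies in $O(n^{3k-2-i})$ of the subgraphs. Hence $u,v$ have $\Omega(\rho\delta'n^{t-1})$ switchers, which contradicts $uv\notin\Gamma$.
\end{proof}

Let $W=\{v:\deg_\Gamma(v)<(1+\rho)n/2\}$. Then $|W|\le4\alpha^2n/\rho\le\alpha n$, and any two vertices outside $W$ have at least $\rho n$ common neighbours in $\Gamma$.

Let $\mathcal D$ be a demand and let $v_1,\dots,v_r\notin W$ be distinct. An \emph{absorber} for $(\mathcal D,v_1,\dots,v_r)$ is a list $(u_i,w_i,Z_i,Z_i')_{i\in[r]}$ on $2rt$ distinct vertices such that $(u_1,\dots,u_r)\in\mathcal D$, $Z_i$ is a switcher for $u_i,w_i$, and $Z_i'$ is a switcher for $w_i,v_i$. The ends are recorded in the list. Choosing the $u_i$ outside $W$, then the $w_i$, and then the switchers, we find at least $\eta'n^{2rt}$ absorbers, where $\eta'=\eta'(\eta,\rho)>0$.

There are $O(n^{2rt})$ absorbers altogether. Select each independently with probability $\zeta n^{1-2rt}$, where $\zeta\ll\eta',\alpha$. By the inequalities of Markov and Chernoff, with positive probability we select $O(\zeta n)$ absorbers, among them $O(\zeta^2n)$ intersecting pairs, and at least $\eta'\zeta n/2$ absorbers for each $(\mathcal D,v_1,\dots,v_r)$. Discard those in intersecting pairs. With $\xi=\eta'\zeta/4$, more than $\xi n$ remain for each $(\mathcal D,v_1,\dots,v_r)$. Let $\mathcal A$ consist of the units on $Z_i\cup\{u_i\}$ and $Z_i'\cup\{w_i\}$ from all remaining absorbers.

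Now take a partial embedding as in the lemma. We perform the missing steps (S1) and (S2) one at a time; there are at most $\xi n$ of them. Suppose that the next step has demand $\mathcal D$ and embeds $r'\in\{1,r\}$ vertices. As $F$ and $H$ have the same order, there are uncovered vertices $v_1,\dots,v_{r'}$, and they lie outside $W$. Extend them arbitrarily to distinct $v_1,\dots,v_r\notin W$, and take an unused absorber for $(\mathcal D,v_1,\dots,v_r)$.

For $i\le r'$, move the slots embedded on $Z_i\cup\{u_i\}$ and $Z_i'\cup\{w_i\}$ to $Z_i\cup\{w_i\}$ and $Z_i'\cup\{v_i\}$. The ends stay fixed, so we still have a partial embedding. It covers $v_1,\dots,v_{r'}$ and frees $u_1,\dots,u_{r'}$, which we use to perform the step. After the last step, place the remaining isolated vertices arbitrarily.\qed

\subsection{Proof of Lemma \ref{lem:T}}
For $x\in[0,\infty)^m$ with coordinates $x_{(1)}\ge\dots\ge x_{(m)}$ in decreasing order, put $L(x)=\sum_{i\le m}\lambda_ix_{(i)}$.

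\begin{lemma}[Tail Lemma]\label{lem:tail}
For every $\beta'>0$ there is $\gamma>0$ such that the following holds. Let $X=(X_1,\dots,X_m)$ have independent, identically distributed coordinates in $[0,1/\sigma]$, with $\EE X_1\le1+\gamma$ and $\PP(L(X)\ge1)\ge\theta-3\gamma$. Then for some $j\in J$,
\[
\PP(X_1<\beta')>1-p_j-\beta'\quad\text{and}\quad\PP(|X_1-1/p_j|<\beta')>p_j-\beta'.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:T}]
Take $\gamma$ from Lemma~\ref{lem:tail} for some $\beta'\ll\beta$. We may assume $\xi<1$. Let $\e\ll\xi,\gamma,\beta'$, and let $\lambda_i'v(K)$ be the class sizes of $K$.

A $k$-tuple of disjoint vertex sets is \emph{$\e$-regular} if its density of crossing edges changes by at most $\e$ when each set is replaced by a subset of at least $\e$ times its size. The weak regularity lemma \cite{Ch} gives a partition $V_0,V_1,\dots,V_t$ of $V(H')$ with $1/\e\le t\le T_0(\e)$, $|V_0|\le\e n$ and $|V_1|=\dots=|V_t|$, in which all but $\e t^k$ of the $k$-tuples of clusters $V_1,\dots,V_t$ are $\e$-regular. Let $\mathcal K$ be the $k$-graph on $[t]$ of $\e$-regular tuples of density at least $2\e$. Let $H^*$ consist of the edges crossing these tuples, so that $e(H')-e(H^*)=O(\e n^k)$.

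Assign nonnegative weights to the ordered edges of $\mathcal K$. An ordered edge of weight $\omega$ puts load $\lambda_i'\omega$ on its $i$th vertex, and each vertex may carry total load at most $1$. Suppose that total weight $(1-\xi/2)t$ is attainable. For each ordered edge in turn, remove $\lfloor(1-\e)\omega|V_1|/v(K)\rfloor$ copies of $K$ with the $i$th class in its $i$th cluster. At least $\e|V_1|$ vertices of each cluster stay unused, so regularity and Erd\H os's theorem supply these copies. They cover all but $\xi n$ vertices.

Otherwise, duality gives nonnegative weights on the clusters with mean less than $1-\xi/2$. Give each vertex the weight of its cluster, and weight $0$ if it lies in $V_0$. The resulting function $w$ has mean less than $1-\xi/2$, and $\sum_i\lambda_i'w(v_i)\ge1$ for every ordered edge $(v_1,\dots,v_k)$ of $H^*$.

Let $Z$ be a set of $\lfloor\xi n/4\rfloor$ vertices of smallest weight, and raise their weights to $w_0=\max_Zw$. The new mean is at most the mean outside $Z$, which is less than $1$. In particular $w_0<1$. Put
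\[
x(v)=\min\Big\{(1+\gamma)\frac{w(v)-w_0}{1-w_0},\ \frac1\sigma\Big\}.
\]
Then $x$ vanishes on $Z$ and has mean at most $1+\gamma$. Since $\sum\lambda_i'=1$, $\lambda_i'\le(1+\gamma)\lambda_i$ and $\lambda_i\ge\sigma$, we have
\begin{equation}\label{eq:cover}
\sum_i\lambda_ix(v_i)\ge1\quad\text{for every ordered edge $(v_1,\dots,v_k)$ of $H^*$}.
\end{equation}

By averaging, some $d$-set $S\subseteq Z$ has degree at least $(\theta-2\gamma)\binom nm$ in $H^*$. Let $X_1,\dots,X_m$ be the values of $x$ at $m$ independent uniform vertices. If these vertices form an edge of $H^*$ with $S$, then $L(X)\ge1$ by \eqref{eq:cover}. So Lemma~\ref{lem:tail} applies and gives some $j\in J$.

Put $A=\{v:|x(v)-1/p_j|<\beta'\}$ and $B=\{v:x(v)<\beta'\}$. Then $||A|-p_jn|\le\beta'n$, and $A\cup B$ misses at most $2\beta'n$ vertices. As $p_{j-1}/p_j+\beta'<1$, \eqref{eq:cover} shows that every edge of $H^*$ inside $A\cup B$ has at least $j$ vertices in $A$. Hence $H'$ is $\beta$-extremal.
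\end{proof}

\subsection{Proof of the Tail Lemma (Lemma \ref{lem:tail})}
Put $N=m+1$, and let $E_1,\dots,E_N$ be independent exponential variables of mean $1$. We need two known results.

\begin{theorem}[Vlassis and Thomas \cite{VT}]\label{thm:VT}
Let $\Psi(x)=\PP\big(\sum_{i\le m}(x_i-1)E_i\le E_N\big)$ for $x\in[0,\infty)^m$. If $X_1,\dots,X_m$ are independent and nonnegative with means at most $1$, then $\PP(\Psi(X)\le\alpha)\le\alpha$ for all $\alpha\in[0,1]$.
\end{theorem}

\begin{theorem}[Ball \cite{Ball}; see {\cite[Section 2.5]{BGVV}}]\label{thm:Ball}
If $\psi$ is a positive, integrable, log-concave function on $\mathbb R^2$, then $x\mapsto(\int_0^\infty\psi(zx)\,dz)^{-1}$, extended by $0$ at the origin, is convex.
\end{theorem}

Put $w_i=\lambda_i/h$ for $i\le m$ and $w_N=(1-p_m)/h$. These weights are nondecreasing and sum to $1/h$. Also $w_1=w_2$ if $m\ge2$, and $w_i=1$ for $4\le i\le m$. Define
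\[
\Phi(y)=\PP\Big(\sum_{i\le N}y_iE_i\le0\Big),\qquad
\mathcal Y=\Big\{y\ne0:\ y_1\ge\dots\ge y_N,\ \sum w_iy_i=0\Big\}.
\]
The function $\Phi$ is continuous on $\mathcal Y$ and invariant under positive scaling, so it attains its maximum there. Suppose that $y\in\mathcal Y$ takes two values, the larger one $j$ times. Then $\Phi(y)=\PP(\sum_{i\le j}E_i\le p_j\sum_{i\le N}E_i)=\theta_j$, because $\sum_{i\le j}E_i/\sum_{i\le N}E_i$ is distributed as the $j$th smallest of $m$ uniform points in $[0,1]$.

\begin{lemma}\label{lem:max}
Every maximizer of $\Phi$ on $\mathcal Y$ takes exactly two values, and the larger value does not occur exactly twice. In particular, $\max_{\mathcal Y}\Phi=\theta$ and $2\notin J$.
\end{lemma}

\begin{proof}
Let $y$ be a maximizer, so $y_1>0>y_N$. If $y_2\le0$, then
\[
\Phi(y)=1-\prod_{i\ge2}(1+|y_i|/y_1)^{-1}.
\]
The $w$-weighted mean of $|y_2|,\dots,|y_N|$ is at least their ordinary mean, since both sequences are nondecreasing. By the AM--GM inequality, replacing $y_2,\dots,y_N$ by their weighted mean increases $\Phi$ unless they are all equal. So it remains to show that $y_2>0$ is impossible. Assume that $y_2>0$.

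\smallskip\noindent\emph{Derivatives.}
The density $f$ of $\sum y_iE_i$ is positive and log-concave. Its characteristic function $\hat f(z)=\prod_l(1-\mathrm izy_l)^{-1}$ is $O(|z|^{-3})$, locally uniformly in $y$. Let
\[
g(u)=\int_0^\infty f(-uz)e^{-z}\,dz=\frac1{2\pi}\int_{\mathbb R}\frac{\hat f(z)}{1-\mathrm izu}\,dz.
\]
Both $f$ and $g$ are continuously differentiable. We may differentiate the inversion formula $\Phi=\frac12-\frac1\pi\int_0^\infty\operatorname{Im}\hat f(z)\,\frac{dz}z$ twice under the integral, which gives
\begin{equation}\label{eq:der}
\partial_i\Phi=-g(y_i),\qquad\partial_i\partial_l\Phi=-(1+\mathbf 1_{i=l})\,g[y_i,y_l].
\end{equation}
Integrating $(z\hat f)'=\hat f\cdot\big(\sum_l(1-\mathrm izy_l)^{-1}-m\big)$ over $\mathbb R$ gives $\sum_lg(y_l)=mg(0)$.

A \emph{block} is a maximal interval $I\subseteq[N]$ on which $y$ has a constant value $y_I$. Write $w(I)=\sum_{i\in I}w_i$. By Lagrange multipliers, there is $\kappa>0$ with $|I|g(y_I)=\kappa w(I)$ for all blocks. Summing gives $mg(0)=\kappa/h$. Hence the function $R=\kappa/g$ satisfies
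\begin{equation}\label{eq:R}
R(y_I)=|I|/w(I),\qquad R(0)=mh.
\end{equation}
By Theorem~\ref{thm:Ball}, applied to $\psi(u,z)=f(-u)e^{-|z|}$, the function $R$ is convex. On $(-\infty,0)$ the function $g$ is analytic, positive and tends to $0$ at $-\infty$, so $R$ is constant on no interval of negative numbers. By \eqref{eq:R}, $R(y_I)\ge R(y_N)$ for every block. These three facts give
\begin{equation}\label{eq:pos}
R'(y_I)>0\quad\text{for every block $I$ other than the last}.
\end{equation}

Define a symmetric matrix $Q$, indexed by the blocks, by
\[
Q_{II'}=R[y_I,y_{I'}]\quad(I\ne I'),\qquad Q_{II}=(1+1/|I|)R'(y_I).
\]
If each $y_I$ moves with velocity $\zeta_I/w(I)$, then by \eqref{eq:der} and \eqref{eq:R} the second derivative of $\Phi$ is $\kappa\,\zeta^TQ\zeta$. Maximality therefore gives
\begin{equation}\label{eq:neg}
\zeta^TQ\zeta\le0\quad\text{whenever }\textstyle\sum_I\zeta_I=0.
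\end{equation}
Each $\partial_i\Phi$ is homogeneous of degree $-1$, and Euler's identity for it reads
\begin{equation}\label{eq:Euler}
Q\omega=(1,\dots,1)^T,\qquad\text{where }\omega_I=w(I)y_I.
\end{equation}

\smallskip\noindent\emph{Reduction to three blocks.}
Let $I$ be a block other than the last, with $|I|\ge2$. If $w$ is constant on $I$, raise the first coordinate in $I$ and lower the last at unit speed. This stays in $\mathcal Y$ for a short time. The first derivative of $\Phi$ is $0$, and the second is $-2g'(y_I)$, which is positive by \eqref{eq:pos}. This is a contradiction. So $w$ is not constant on $I$, which forces $3\in I$.

Next, suppose that a singleton block $\{i\}$ precedes a block $I$ other than the last. Let $\zeta$ be $1$ on $\{i\}$, $-1$ on $I$, and $0$ elsewhere. By convexity and \eqref{eq:pos},
\[
\zeta^TQ\zeta=2R'(y_i)-2R[y_i,y_I]+(1+1/|I|)R'(y_I)>0,
\]
contrary to \eqref{eq:neg}.

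Since $y_2>0$, these two observations show that the first block is $[j]$ for some $j\ge3$. If there are two blocks, then $y$ has the form stated in the lemma. Thus the assumption $y_2>0$ needs to be refuted only when there are more than two blocks, and then the observations force the blocks to be $[j]$, $\{j+1\}$ and $\{j+2,\dots,N\}$.

\smallskip\noindent\emph{Three blocks.}
Denote the three values by $r>s>t$. The blocks have weights $a=j-1$, $1$ and $b=1/h-j$, so $ar+s+bt=0$. Put $\Delta=1/h-m\ge0$ and $x=(s-t)/(r-t)\in(0,1)$. By \eqref{eq:R},
\[
R(r)=1+1/a,\quad R(s)=1,\quad R(t)=1-\Delta/b,\quad R(0)=1-\Delta h.
\]
Hence $Q_{12}=1/(a(r-s))$, and the middle row of \eqref{eq:Euler} becomes
\begin{equation}\label{eq:row}
s\Big(\frac1{r-s}+2R'(s)\Big)=\frac{\Delta|t|}{s-t}.
\end{equation}
We claim that
\begin{equation}\label{eq:key}
xQ_{12}<(1+x)R'(s).
\end{equation}
If $\Delta>0$, then $s>0$ by \eqref{eq:row}. Using \eqref{eq:row} and $|t|/h=a(r-t)+(s-t)$, we get
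\[
xQ_{12}<\frac{\Delta|t|}{as(r-t)}=\Big(1+\frac xa\Big)\frac{\Delta h}s=\Big(1+\frac xa\Big)R[0,s]\le(1+x)R'(s).
\]
If $\Delta=0$, then $s=0$, $ar=b|t|$, and the last block has size $b$. For $z\ge0$, the density $f(z)$ is proportional to
\[
\int_0^\infty(z+v)^ae^{-(z+v)/r}\,v^{b-1}e^{-v/|t|}\,dv.
\]
Therefore
\[
R'(0)=\frac{f'(0)}{f(0)}=\frac{a(1/r+1/|t|)}{a+b-1}-\frac1r=\frac1{r(a+b-1)}>\frac1{r(a+b)}=xQ_{12}.
\]
This proves \eqref{eq:key}.

Let $\zeta=(-1,1,0)^T$ and $\zeta'=(0,1,-1)^T$. Since $Q_{13}=(1-x)Q_{12}+xQ_{23}$ and $Q_{23}\le R'(s)$, \eqref{eq:key} gives
\[
\zeta^TQ\zeta'=2R'(s)-xQ_{12}-(1-x)Q_{23}>0.
\]
Now $\omega=-ar\zeta+b|t|\zeta'$, and $\zeta^TQ\omega=0$ by \eqref{eq:Euler}. Hence $ar\,\zeta^TQ\zeta=b|t|\,\zeta^TQ\zeta'>0$, contrary to \eqref{eq:neg}. So a maximizer has two blocks, and the first has size $1$ or at least $3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tail}]
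Call $x\in[0,\infty)^m$ \emph{critical} if, for some $j\in J$, it has $j$ coordinates equal to $1/p_j$ and all others $0$. If $L(x)=1$, then $y=(x_{(1)}-1,\dots,x_{(m)}-1,-1)$ lies in $\mathcal Y$, and $\Psi(x)=\Phi(y)$. If $L(x)>1$, then $\Psi(x)<\Psi(x/L(x))$, because $\sum_{i\le m}x_iE_i/\sum_{i\le N}E_i$ has support $[0,x_{(1)}]\supseteq[1,L(x)]$. So Lemma~\ref{lem:max} shows that
\begin{equation}\label{eq:Psi}
L(x)\ge1\ \text{ implies }\ \Psi(x)\le\theta,\ \text{ with equality only if $x$ is critical}.
\end{equation}
Let $X_1,\dots,X_m\in[0,1/\sigma]$ be independent with means at most $1$. Their laws may differ. Theorem~\ref{thm:VT} and \eqref{eq:Psi} give $\PP(L(X)\ge1)\le\theta$. We claim that equality implies the following.
\begin{itemize}
\item[$(*)$] $\EE X_1=1$, and each $u>0$ in the support of $X_1$ is the first coordinate of a critical vector in the support of $X$.
\end{itemize}
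Let $X_1'\ge0$ be independent of $X_2,\dots,X_m$, with $\PP(\Psi(X_1',X_2,\dots,X_m)\le\theta)\ge\theta$. Then $\EE X_1'\ge1$. Otherwise we could replace $X_1'$ by $1/\sigma$ with a small independent probability $\e$ and keep its mean below $1$. By \eqref{eq:Psi}, the probability that $\Psi\le\theta$ would become at least $(1-\e)\theta+\e>\theta$, contrary to Theorem~\ref{thm:VT}. In particular, $\EE X_1=1$.

Suppose that some $u>0$ violates $(*)$. By \eqref{eq:Psi}, continuity and compactness, there is $0<\e<u/2$ such that $\Psi(x_1-\e,x_2,\dots,x_m)\le\theta$ for all $x$ in the support of $X$ with $L(x)\ge1$ and $|x_1-u|<\e$. Then $X_1'=X_1-\e\mathbf 1_{|X_1-u|<\e}$ contradicts the previous paragraph. This proves $(*)$.

Now suppose that equality holds and all $X_i$ have the same law $\nu$. By $(*)$, $\nu$ is a convex combination of the laws $\nu_j$, $j\in J$, where $\nu_j$ has mass $p_j$ at $1/p_j$ and the rest at $0$. Suppose that two indices $j<j'$ both occur. Expand $\nu^{\otimes m}$ as a convex combination of products. Each product gives $\{L\ge1\}$ probability at most $\theta$, so equality also holds for $\nu_{j'}\otimes\nu_j^{\otimes(m-1)}$. This contradicts $(*)$, since only one coordinate can equal $1/p_{j'}$ while $j'\ge2$. Hence $\nu=\nu_j$ for some $j\in J$.

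Finally, if the lemma fails, take counterexamples with $\gamma\to0$ whose laws converge weakly. The set $\{L\ge1\}$ is closed, so the limit law has mean at most $1$ and $\PP(L(X)\ge1)\ge\theta$. It is therefore some $\nu_j$ with $j\in J$, a contradiction.
\end{proof}

\begin{proof}[Proof of Fact \ref{fact:J}]
Lemma~\ref{lem:max} excludes $j=2$. Suppose that $m\ge3$, and put $P_i=\PP(\Bin(m,p_3)=i)$. Since $p_3\le2/(k-1)$, we have $P_{i+1}\le2P_i/(i+1)$ for $i\ge2$. Since $\sigma\ge p_3/4$, we have $\theta_1\ge1-(1-p_3/4)^m=\sum_i(1-(3/4)^i)P_i$. Hence
\[
\theta_1-\theta_3\ge\frac7{16}P_2-\sum_{i\ge3}\Big(\frac34\Big)^iP_i\ge\Big(\frac7{16}-\frac12\sum_{i\ge3}\frac{(3/2)^i}{i!}\Big)P_2>0.
\]
Finally, let $m=k-1\ge4$ and $x=mh\le1$. Then
\[
\theta_m=x^m(1-1/m)^m<x/e<(1-e^{-1/2})x\le1-e^{-x/2}\le\theta_1.\qedhere
\]
\end{proof}

\section{The Extremal Theorem}\label{sec:E}

We now prove Theorem~\ref{thm:E}. Let $\beta\ll\e\ll1$ and $\beta_1=\beta^{1/3}$. Let $j\in J$ and $A_0\subseteq V$ witness that $H$ is $\beta$-extremal. We first replace $A_0$ by a better set $A$. We then embed a few edges of $F$ so as to cover the atypical vertices and make up for any shortage of vertices in $A$. Every other edge of $F$ will receive exactly $j$ vertices of $A$.

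\subsection{Classifying vertices}
Given a set $A$ with complement $B$, call a $k$-set \emph{missing} if it is a non-edge with exactly $j$ vertices in $A$. Call an edge \emph{deficient} if it has fewer than $j$ vertices in $A$. For a $d$-set $S\subseteq B$, let $\operatorname{def}(S)$ and $\operatorname{mis}(S)$ count the deficient edges and missing sets containing $S$. By \eqref{eq:deg},
\begin{equation}\label{eq:defmis}
\operatorname{def}(S)-\operatorname{mis}(S)\ge\deg(S)-D_j(|A|)>D_j(a_j-1)-D_j(|A|).
\end{equation}
We also note that
\begin{equation}\label{eq:diff}
D_j(a+1)-D_j(a)=\binom a{j-1}\binom{n-a-d-1}{m-j}.
\end{equation}
Each missing set has $k-j\ge d$ vertices in $B$. Summing \eqref{eq:defmis} over $S$ therefore shows that there are $O(\beta n^k)$ missing sets with respect to $A_0$.

Let $A$ be the set of vertices $v$ that lie in at least $\e^2n^{k-1}$ edges $f$ with $|(f-v)\cap A_0|<j$, and let $B=V\setminus A$. With respect to $A_0$, a vertex of $A\setminus A_0$ lies in at least $\e^2n^{k-1}$ deficient edges, and a vertex of $A_0\setminus A$ lies in $\Omega(n^{k-1})$ missing sets. Hence $|A\triangle A_0|\le\sqrt\beta\,n$.

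From now on, the two terms refer to $A$. There are $O(\sqrt\beta\,n^k)$ deficient edges and missing sets. Each $v\in B$ lies in at most $2\e^2n^{k-1}$ deficient edges. Summing \eqref{eq:defmis} over $S\ni v$ shows that it lies in $O(\e^2n^{k-1})$ missing sets. Call a vertex or pair $S$ \emph{good} if it lies in at most $\e n^{k-|S|}$ missing sets, and \emph{bad} otherwise. Then all vertices of $B$ are good.

Each $v\in A$ lies in at least $\e^2n^{k-1}/2$ edges with at most $j$ vertices in $A$. Let $i(v)\in[j]$ be the least $i$ such that $v$ lies in at least $\e^3n^{k-1}$ edges with exactly $i$ vertices in $A$. Put
\[
W=\{v\in A:\ v\text{ is bad or }i(v)<j\},\qquad q=a_j-|A|.
\]
The bounds above give $|W|,|q|\le\beta_1n$, and there are at most $\beta_1n^2$ bad pairs. Every vertex outside $W$ is good and lies in at most $2\e^2n^{k-1}$ deficient edges.

\subsection{Building a small partial embedding}
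We need two lemmas. The first limits the deficient edges through one vertex when $j\ge4$.

\begin{lemma}\label{lem:ratio}
Let $j\in J$ with $j\ge4$, and put $b_i=\PP(\Bin(m-1,p_j)=i-1)$. For $1\le i<j$,
\[
b_i+\dots+b_{j-1}\le\tfrac{15}8\big(j-\max\{i,2\}\big)\,b_j.
\]
\end{lemma}

\begin{proof}
Write $a=j-1$ and $p=p_j=ah$, so that $p_{j-1}=p-h$. As $\theta_j\ge\theta_{j-1}$,
\[
\PP(\Bin(m,p)=a)\le\PP(\Bin(m,p)\ge a)-\theta_{j-1}=a\binom ma\int_{p-h}^pu^{a-1}(1-u)^{m-a}\,du.
\]
Substitute $u=p-xh$ and divide by the left side. This gives
\[
1\le\int_0^1\Big(1-\frac xa\Big)^{a-1}\Big(1+\frac{xh}{1-p}\Big)^{m-a}dx.
\]
Since $1+z\le e^z$, it follows that $(m-a)h/(1-p)\ge(a-1)/a$. So for $1\le i\le a$,
\[
\frac{b_i}{b_{i+1}}=\frac{i(1-p)}{(m-i)ah}\le\frac i{j-2}.
\]
Hence $b_i\le\frac32b_j$ for all $i<j$, and $b_1\le\frac34b_j$. The lemma follows because $j-2\ge2$.
\end{proof}

The second lemma explains the term $c(F)$. Its proof uses the delta-system method.

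\begin{lemma}\label{lem:cherry}
Let $H_0$ be a $k$-graph on $N$ vertices, $N$ large, with no cherry and with $\delta_d(H_0)>\binom{N-d-2}{k-d-2}$. Then $(k,d)=(3,1)$ and every component of $H_0$ has four vertices.
\end{lemma}

\begin{proof}
Considering a $d$-set that contains $v$ and avoids $x,y$, we see that
\begin{itemize}
\item[$(\dagger)$] there are no distinct $v,x,y$ such that every edge through $v$ contains $x$ and $y$.
\end{itemize}
In a $3$-graph without cherries, any two edges in the same component share two vertices. So each component has at most four vertices or consists of triples through a common pair. If $k=3$, then $(\dagger)$ leaves only components on four vertices, and $\delta_d(H_0)>0$ forces $d=1$.

Let $k\ge4$. By averaging, every vertex has degree $\Omega(N^{k-3})$. Call a set $S$ with $1\le|S|\le3$ a \emph{kernel} if some $2k$ edges intersect pairwise in exactly $S$. An edge meeting a kernel in exactly one vertex would form a cherry with one of these edges. So this does not happen. It follows that no kernel is a singleton and no two kernels meet in exactly one vertex.

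If $S$ is not a kernel, then all edges containing $S$ meet a set of at most $2k^2$ vertices outside $S$. Applying this three times shows that a vertex in no kernel has degree $O(N^{k-4})$. Hence the kernels cover all vertices.

Suppose that a kernel $xy$ lies in a kernel $xyv$. Every edge through $v$ contains one of $x,y$, and hence both, contrary to $(\dagger)$. So each kernel of size two is disjoint from all other kernels. The kernels of size three form a $3$-graph without cherries. A component of it with more than $k+1$ vertices would consist of at least $k$ triples $xyv_i$. An edge containing exactly one of $x,y$ would have to contain every $v_i$, which is impossible. Then $v_1,x,y$ contradict $(\dagger)$.

Thus the kernels of size two and these components partition $V(H_0)$ into parts of size at most $k+1$, and no edge meets a part in exactly one vertex. All degrees are then $O(N^{\lfloor k/2\rfloor-1})$, which forces $k=4$. A kernel of size three would now lie in an edge whose fourth vertex is in another part, so all parts are pairs. Every edge is a union of two parts. This gives $\delta_1\le N/2-1$, $\delta_2\le1$ and $\delta_3=0$, contrary to the hypothesis.
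\end{proof}

List the edges of each cycle of $F$ in order as $f_1,\dots,f_s$. If $j\ge4$, let $Y_0$ be the set of all joints of $F$. If $j=1$, let $Y_0$ consist of the joints $f_{2i-1}\cap f_{2i}$, $1\le i\le s/2$, of all cycles. In both cases
\begin{equation}\label{eq:Y0}
je(F)-|Y_0|=a_j\quad\text{and}\quad|Y_0|\ge e(F)/3.
\end{equation}
A \emph{start} consists of a set $Y$ of joints, a set of \emph{placed} edges of $F$ with union $U$, and an injection $\varphi:U\to V$, such that the following hold.
\begin{enumerate}[(i)]
\item Placed edges are mapped to edges of $H$. A joint in $U$ belongs to $Y$ if and only if its image is in $A$.
\item For each unplaced edge $f$ we have $|f\cap Y|\le j$, and $\varphi(f\cap U)$ is empty, a good vertex or a good pair.
\item $W\subseteq\varphi(U)$, and $|U|,|Y\triangle Y_0|=O(\beta_1n)$.
\end{enumerate}
The \emph{gain} of the start is
\[
\sum_{f\text{ placed}}\big(j-|\varphi(f)\cap A|\big)+|Y|-|Y_0|.
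\]

\begin{claim}\label{clm:start}
There is a start with gain at least $q$.
\end{claim}

\begin{proof}
The \emph{sites} of a cycle are the cherries $\{f_{4i-3},f_{4i-2}\}$ with $1\le i\le\max\{1,\lfloor s/4\rfloor\}$, with their outer joints as ends. There are at least $e(F)/7$ sites, and no edge meets two of them. An edge outside a site contains both of its ends only if the cycle is a triangle. We use a different site for each placement. Except at the very end of the proof, $Y$ is obtained from $Y_0$ by deleting the joints mapped into $B$.

We first show how to cover $W$ while avoiding any $O(\beta_1n)$ vertices outside $W$ that are already used. Let $v\in W$. There are $\Omega(\e^6n^{2k-2})$ cherries with centre $v$ in which both edges have exactly $i(v)$ vertices in $A$. Choose their ends in $A$ if $i(v)\ge2$; otherwise the ends lie in $B$. Only $O(\beta_1n^{2k-2})$ of these cherries meet $W-v$, meet a used vertex, or have a bad pair of ends. So we can greedily map a site onto one of the others, for each $v\in W$ in turn. This contributes $0$ to the gain if $j=1$. If $j\ge4$, it contributes
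\[
g(v)=2\big(j-\max\{i(v),2\}\big)\ge0.
\]
We may therefore assume that $q\ge1$. In the cases below, $W$ is covered last.

\smallskip\noindent\textbf{Case 1.} $j\ge4$.

We may assume that $\sum_{v\in W}g(v)\le q-1$. It suffices to find $q$ disjoint deficient edges avoiding $W$. Indeed, let such an edge have $i$ vertices in $A$. Map the first edge of a site onto it, sending as many joints as possible into $A$. This contributes $j-\max\{i,2\}\ge1$ to the gain, and preserves (ii).

Give a $k$-set $f$ the \emph{mass} $\binom{|f\cap B|}d$. For deficient edges and missing sets the mass lies between $1$ and $2^k$. Put $\Lambda=b_j\binom{|B|}d\binom n{m-1}=\Omega(n^{k-1})$. Summing \eqref{eq:defmis} over all $S$ and using \eqref{eq:diff}, we obtain
\begin{equation}\label{eq:mass}
\text{mass of deficient edges}>\text{mass of missing sets}+0.99(q-1)\Lambda.
\end{equation}
For $v\in A$ and $1\le i<j$, the $k$-sets through $v$ with exactly $i$ vertices in $A$ have total mass
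\[
\binom{|B|}d\binom{|A|-1}{i-1}\binom{|B|-d}{m-i}=\big(b_i/b_j+O(\beta_1)\big)\Lambda.
\]
If $i(v)<j$, then by Lemma~\ref{lem:ratio} the deficient edges through $v$ have mass at most
\[
\big(\tfrac{15}{16}g(v)+O(\e^3)\big)\Lambda\le0.95\,g(v)\Lambda.
\]
Every other vertex of $W$ lies in $O(\e^3n^{k-1})$ deficient edges and in more than $\e n^{k-1}$ missing sets. So the deficient edges through those vertices have total mass at most that of the missing sets.

By \eqref{eq:mass}, the deficient edges avoiding $W$ have mass strictly greater than $0.04(q-1)\Lambda$. Those that meet a given set of at most $k(q-1)$ vertices have mass $O(\e^2(q-1)n^{k-1})$. Hence a maximal matching of them has at least $q$ edges.

\smallskip\noindent\textbf{Case 2.} $j=1$ and $q\ge2$.

Now the deficient edges are the edges inside $B$. By \eqref{eq:defmis} and \eqref{eq:diff} there are $\Omega(qn^{k-1})$ of them, and any $2kq$ vertices meet only $O(\e^2qn^{k-1})$ of them. An $n$-vertex $k$-graph without cherries has $O(n^{k-2})$ edges \cite{FF}. So we can greedily find $q$ disjoint cherries inside $B$.

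Choose $q$ sites. If a site is not in a triangle, map it onto one of these cherries. Its centre leaves $Y$, so this contributes $2-1=1$ to the gain. If the site is in a triangle, place only the edge $f_3$ of that triangle, on one edge of the cherry. The joints of $f_3$ are not in $Y_0$, so this also contributes $1$. No unplaced edge contains two of the vertices embedded in this way.

\smallskip\noindent\textbf{Case 3.} $j=1$ and $q=1$.

Here $|B|=n-\tau+1$, and $\delta_d(H[B])>c(F)$ by \eqref{eq:deg}. We place at most two edges inside $B$. When covering $W$, we then avoid the boundedly many sites that lie within two edges of them.

If $F$ has an odd cycle, place its last edge $f_s$ on any edge inside $B$. The joints of $f_s$ are not in $Y_0$, so the gain is $1$. If all cycles are even and $H[B]$ contains a cherry, use it as in Case~2.

Otherwise Lemma~\ref{lem:cherry} shows that $(k,d)=(3,1)$, $4\mid n-\tau+1$ and $\delta_1(H[B])\le3$. Hence $c(F)\ne3$, so some cycle has length at least six. Place its edges $f_1$ and $f_4$ on edges from two different components of $H[B]$. In $Y$, replace the two joints $f_1\cap f_2$ and $f_3\cap f_4$ by $f_2\cap f_3$. Conditions (i) and (ii) hold, and the gain is $2-1=1$.
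\end{proof}

\subsection{Completing the embedding}
Take a start from Claim~\ref{clm:start}. Its gain exceeds $q$ by $O(\beta_1n)$, while $|Y\setminus U|=\Omega(n)$. Delete joints of $Y\setminus U$ from $Y$ until the gain is exactly $q$.

Let $X\subseteq V(F)$ consist of $\varphi^{-1}(A)$, of $Y$, and of $j-|f\cap Y|$ private vertices from each unplaced edge $f$. There are enough private vertices because $j\le k-2$, by Fact~\ref{fact:J}. The joints in $X$ are exactly those in $Y$, so \eqref{eq:Y0} gives
\[
|X|=\sum_{f\in E(F)}|f\cap X|-|Y|=a_j-q=|A|.
\]
Extend $\varphi$ by independent uniformly random bijections
\[
X\setminus U\to A\setminus\varphi(U),\qquad V(F)\setminus(X\cup U)\to B\setminus\varphi(U).
\]
All four sets have size $\Omega(n)$. We use the local lemma for random bijections.

\begin{lemma}[\cite{LuS}; see {\cite[Theorem 1.1]{HaS}}]\label{lem:LLL}
Consider independent uniformly random bijections between finite sets, and a family of events, each of which prescribes the images of some elements. Call two events \emph{related} if they involve a common element of a domain or of a range. Suppose that, for every event, the probabilities of the events related to it, itself included, sum to at most $1/4$. Then with positive probability none of the events occurs.
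\end{lemma}

For each unplaced edge $f$, take one event for each possible assignment of images to $f\setminus U$ that sends $f$ to a non-edge. As $|f\cap X|=j$, this non-edge is a missing set. Each such event has probability $O(n^{-|f\setminus U|})$. By (ii) and the bound on the number of missing sets, the events belonging to $f$ have total probability $O(\e)$. So the same holds for the events involving a given vertex of $F$.

Now fix $v\in V\setminus\varphi(U)$. It is good by (iii). The events involving $v$ that belong to edges disjoint from $U$ have total probability $O(n\cdot\e n^{k-1}\cdot n^{-k})=O(\e)$. Those that belong to edges meeting $U$ have total probability $O(|U|/n)=O(\e)$.

Each event involves at most $2k$ vertices, so Lemma~\ref{lem:LLL} applies. An outcome avoiding all the events embeds $F$ in $H$. This proves Theorem~\ref{thm:E}.\qed

\section{Concluding remarks}\label{sec:CR}

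In graphs, and in $3$-graphs, odd cycles raise the threshold. For large uniformity they do not. Fix $d$, let $k\to\infty$, and let $F$ be spanning. Then $\theta_1\le1-e^{-2/3}+o(1)<0.49$, while $\theta_{\lfloor k/2\rfloor}\to1/2$ by the central limit theorem. So for large $k$, and $n$ large in terms of $k$, the maximum in \eqref{eq:deg} is attained at some $j\ge4$ and does not depend on $F$. The exact degree that forces a loose Hamilton cycle then forces every spanning union of loose cycles. In this range the construction with $j=1$, which \cite{BHS} conjectured to be asymptotically extremal for $d=1$, is not extremal.

Theorem~\ref{thm:main} does not cover the range $v(F)=o(n)$, nor the range $v(F)<5n/2^k$ when $d=1$. For $(k,d)=(3,1)$, some restriction on $v(F)$ is necessary. Two disjoint cliques of order $n/2$ have minimum vertex degree about $\frac14\binom n2$ and contain no loose cycle on about $0.51n$ vertices, although the right side of \eqref{eq:deg} for such a cycle is less than $0.24\binom n2$. We do not know whether the condition $\mu\ge5/2^k$ can be dropped for $k\ge4$.

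\end{document}
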